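\documentclass[a4paper,fleqn]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage{enumitem}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\DE}{\mathrel{\mathop:}=}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\begin{flushleft}
{\Large\bf Eigenvalue asymptotics of canonical systems:\\[2mm]
an exact trace formula and Weyl laws of fractional order}
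\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent
\textbf{Abstract:}
We prove a trace formula for two-dimensional canonical systems with discrete spectrum. It expresses the
distribution of the positive and of the negative eigenvalues through areas enclosed by Gaussian paths whose
covariance is the integrated Hamiltonian. The formula is an identity between positive measures and requires no
regularity of the Hamiltonian. It gives all Schatten--von~Neumann norms of the inverse of the model operator,
and a necessary and sufficient condition for regularly varying eigenvalue asymptotics.

For Hamiltonians of rank one we deduce a formula for the constant in Weyl's law. We apply it when the rotation
angle is a fractional Brownian motion, a Weierstra{\ss} function, or Riemann's non-differentiable function.
The second case confirms a conjecture of Langer, Reiffenstein and Woracek.

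\medskip\noindent
\textbf{AMS MSC 2020:} 34L20, 34L15, 60J65, 47B10\\
\textbf{Keywords:} canonical system, trace formula, eigenvalue asymptotics, stochastic area, Bessel bridge}

\section{Introduction}

Let $H=\bigl(\begin{smallmatrix}h_1&h_3\\h_3&h_2\end{smallmatrix}\bigr)$ be a locally integrable function on
$[a,b)$ whose values are real positive semi-definite matrices. The \emph{canonical system} with
\emph{Hamiltonian} $H$ is
\begin{equation}\label{sys}
 y'(t)=zJH(t)y(t),\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad z\in\mathbb C.
\end{equation}
Jacobi matrices, strings, and one-dimensional Schr\"odinger and Dirac operators can all be written in this form;
see \cite{Re}. Suppose that the spectrum $\sigma_H$ is discrete, and set
\[
 n_H^\pm(r)\DE\#\{\lambda\in\sigma_H\mid 0<\pm\lambda<r\},\qquad n_H\DE n_H^++n_H^-.
\]
This paper is about the following question:
\begin{equation}\label{question}
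 \text{\emph{Given $\rho>0$, when does $r^{-\rho}n_H^\pm(r)$ converge, and what is the limit?}}
\end{equation}
If $H$ is integrable and $\rho=1$, the Krein--de~Branges formula \cite{dB} says that the limit exists and equals
$\frac1\pi\int_a^b\sqrt{\det H}$. For other exponents there are answers in particular classes, for instance for
Sturm--Liouville problems \cite{AM} and self-similar strings \cite{SV}.

For general Hamiltonians the published results describe the order of magnitude of $n_H$. Romanov and Woracek
\cite{RW} characterised discreteness of $\sigma_H$ and convergence of $\sum|\lambda|^{-p}$ for $p>1$. Langer,
Reiffenstein and Woracek \cite{LRW} determined the Stieltjes transform of $n_H(\sqrt x)/x$ up to universal
factors, which settled the remaining range $p\le1$. They point out that these factors are inherent in their
method, so that it cannot answer \eqref{question}.

We replace the two-sided estimate by an identity. As in \cite{LRW}, normalise $H$ by a rotation so that
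$\int_a^bh_1<\infty$, and put $H=\diag(1,0)$ to the left of $a$. For $s<t$ consider the centred Gaussian path
$(X_1,X_2)$ in the plane which starts from $0$ at time $s$ and has independent increments with covariance
$H(u)\dd u$. Condition it on $X_1(t)=0$ and take the signed area between the path and its chord. Let $Q_{s,t}$
be the sum of four independent copies of this area, and let
\[
 \mathrm d\mu_H(s,t)\DE\frac{h_1(s)h_1(t)}{\bigl(\int_s^th_1\bigr)^2}\dd s\dd t,\qquad -\infty<s<t<b.
\]
Our main result, Theorem~\ref{main}, states that on $\tau>0$
\begin{equation}\label{intro1}
 \sum_{\lambda\in\sigma_H,\ \pm\lambda>0}e^{-\tau|\lambda|}\,\frac{\mathrm d\tau}{\tau}
 =\int\PP\bigl(\pm Q_{s,t}\in\mathrm d\tau\bigr)\dd\mu_H(s,t).
\end{equation}
No smoothness of $H$ and no bound on the density of $\sigma_H$ is assumed. The contribution of each interval
$(s,t)$ is non-negative and depends only on $H$ in that interval. Two special cases are
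\begin{align}
 \int_0^\infty\frac1{x+r^2}\cdot\frac{n_H(\sqrt x)}x\dd x
 &=\frac2{r^2}\int\E\bigl[1-\cos(rQ_{s,t})\bigr]\dd\mu_H, && r>0,\label{intro2}\\
 \sum_{\lambda\in\sigma_H}\frac1{|\lambda|^p}&=\frac1{\Gamma(p)}\int\E|Q_{s,t}|^p\dd\mu_H, && p>0.\label{intro3}
\end{align}
The left-hand side of \eqref{intro2} is the quantity estimated in \cite[Theorem~3.2]{LRW}. The answer to
\eqref{question}, given in Theorem~\ref{asy} for general regularly varying comparison functions, is
\[
 \lim_{r\to\infty}\frac{n_H^\pm(r)}{r^\rho}
 =\frac1{\Gamma(\rho)}\lim_{\tau\to0}\tau^\rho\int\PP(\pm Q_{s,t}>\tau)\dd\mu_H,
\]
where either side exists as a finite limit if the other one does.

To evaluate such limits we use that the area is \emph{linear} in $X_2$. Let $H(t)$ be the orthogonal projection
onto the line with angle $\varphi(t)$. Our second main result, Theorem~\ref{weyl}, concerns angles whose
magnifications $\ell^{-\nu}\varphi(s+\ell\,\cdot)$ at a random point $s$ converge in law, modulo constants, to a
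random function $\Psi$. Under a mean square H\"older condition we show that
\begin{equation}\label{intro4}
 \lim_{r\to\infty}\frac{n_H^\pm(r)}{r^\rho}
 =\frac{b-a}{\Gamma(\rho)}\;\E\Bigl(\frac12\int_0^1\Psi\dd R\Bigr)_\pm^{\rho},\qquad\rho=\frac1{1+\nu}.
\end{equation}
Here $R$ is the squared length of an independent Brownian bridge in $\R^4$, and $x_\pm\DE\max\{\pm x,0\}$.
On the interval $[0,1]$ this theorem has the following consequences.
\begin{itemize}[label=$\triangleright$]
\item If $\varphi$ is a fractional Brownian motion, Weyl's law holds almost surely, and the constant is a moment
 of a Sobolev norm of $R$. For Brownian motion, $n_H^\pm(r)\sim(3/2)^{1/3}\,\Gamma(1/3)^{-2}\,r^{2/3}$.
\item If $\varphi(t)=\sum\alpha^n\cos(\beta^n\pi t)$ with $0<\alpha<1<\alpha\beta$, then
 $n_H(r)\sim r^\rho G(\log r)$ with $G$ continuous, periodic and positive. In \cite[\S7.2]{LRW} the order of
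 magnitude of the growth is found when $\beta$ is an even integer and $\alpha\beta>1+\frac\pi2$, and it is
 conjectured for all $\alpha\beta>1$.
\item If $\varphi(t)=\sum n^{-2}\sin(\pi n^2t)$, then $n_H(r)\sim c\,r^{4/7}$ with $0<c<\infty$.
\end{itemize}

The probabilistic ingredients have a long history. Proposition~\ref{levy} is a version of L\'evy's area formula
\cite{Le}, proved by the Riccati method of Cameron and Martin. For a Krein string, \eqref{intro1} amounts to the
known relation between the heat trace and the loop measure of a diffusion, see Lupu \cite{Lu}, combined with the
decomposition of Pitman and Yor \cite{PY}, in which Bessel bridges of dimension four occur. For the homogeneous
string the moments of $Q_{s,t}$ are the values of Riemann's $\xi$-function discussed in \cite{BPY}. The closest
result for general systems is due to Kwa\'snicki \cite{Kw}. Using the indefinite strings of \cite{EK}, he
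represents Weyl coefficients by functionals of Brownian excursions; this describes the spectral measure, whereas
\eqref{intro1} describes the counting measure. Functionals of Brownian bridges were used to prove a Weyl law for
a rough positive weight in the plane in \cite{BW}. Our proof works directly with \eqref{sys} and needs no theory
of loops or excursions.

The right-hand side of \eqref{intro1} is explicit in the sense in which the Feynman--Kac formula is: it is a
Gaussian integral, and one cannot expect a closed form in general. Since we pass to $n_H^\pm$ by Tauberian
arguments, we obtain leading terms but no remainder estimates.

\subsubsection*{Structure of the manuscript}

Section~\ref{S2} fixes the notation and defines the area. The trace formula is stated and proved in
Section~\ref{S3}. In Section~\ref{S4} we derive the results on Schatten--von~Neumann norms and on asymptotics.
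Section~\ref{S5} contains the proof of \eqref{intro4}, and Section~\ref{S6} the examples.

\section{Preliminaries}\label{S2}

\subsection{Canonical systems}

We follow the conventions of \cite[\S2]{LRW}. Thus $\mathbb H_{a,b}$ is the set of Hamiltonians on $[a,b)$ that
are non-zero a.e. After a change of variable we may assume that $b<\infty$. One speaks of the \emph{limit circle
case} if $H$ is integrable, and of the \emph{limit point case} otherwise. Put
$\xi_\phi\DE(\cos\phi,\sin\phi)^T$. An interval on which $H$ is a scalar function times a fixed matrix
$\xi_\phi\xi_\phi^T$ is called \emph{indivisible}, and $H$ is \emph{definite} if $(a,b)$ is not such an interval.

The model operator $A_H$ is defined by the boundary condition $y_1(a)=0$, together with $y_2(b)=0$ in the limit
circle case. Its spectrum $\sigma_H$ is simple. If $\sigma_H$ is discrete, a rotation of $H$ achieves
$\int_a^bh_1<\infty$. This changes $n_H^\pm$ by a bounded amount and ensures $0\notin\sigma_H$; see
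\cite[Remark~2.8]{LRW}.

We always extend $H$ by $\diag(1,0)$ to $(-\infty,a)$, and write
\[
 \Omega(s,t)\DE\int_s^tH(u)\dd u,\qquad\omega_j(s,t)\DE\int_s^th_j(u)\dd u.
\]
If $H$ is integrable on $(s,t)$, let $Y(t,s;z)$ be the matrix with $y(t)=Y(t,s;z)y(s)$ for all solutions of
\eqref{sys}. Let $\sigma_c$ be the set of zeros of $Y_{22}(c,a;\cdot)$. We use three known facts.
\begin{enumerate}[label=(F\arabic*)]
\item The function $Y(t,s;\cdot)$ is real, entire and of exponential type, and has determinant $1$. If
 $\omega_1(s,t)>0$, the zeros of $Y_{21}$ and $Y_{22}$ are real and simple, and they interlace. In the limit
 circle case $\sigma_H=\sigma_b$. See \cite{Re}.
\item Let $\int_a^bh_1<\infty$. Suppose that $H|_{(a,c)}$ is definite and that $c$ is not an inner point of an
 indivisible interval. Then $A_{H|_{(a,c)}}^{-1}$ is unitarily equivalent to the compression of $A_H^{-1}$ to the
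 functions supported in $(a,c)$. See \cite[Lemma~3.9]{LRW}.
\item For real $z$, the polar angle $\theta$ of a real solution satisfies $\theta'=z\,\xi_\theta^TH\xi_\theta$. Up
 to an error bounded by an absolute constant, the number of zeros between $0$ and $z$ of any non-zero entry of
 $Y(t,s;\cdot)$ equals $|\theta(t)-\theta(s)|/\pi$, whichever solution is used; see \cite{RS}. So, up to bounded
 errors, these numbers are additive in the interval and invariant under rotations of $H$.
\end{enumerate}
We write $f\lesssim g$ if $f\le Cg$ with a constant $C$, and $f\asymp g$ if $f\lesssim g\lesssim f$.

\subsection{The area variable}

Let $\mathcal D$ be the set of pairs $-\infty<s<t\le b$ such that $H$ is integrable on $(s,t)$ and
$\omega_1(s,t)>0$. Fix $(s,t)\in\mathcal D$. With a planar Brownian motion $B$ put
\[
 X(u)\DE\int_s^uH(x)^{1/2}\dd B(x),\qquad
 \mathring X(u)\DE X(u)-X_1(t)v(u),\qquad v(u)\DE\frac{\Omega(s,u)\binom10}{\omega_1(s,t)}
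\]
for $u\in[s,t]$. The Gaussian process $\mathring X$ is uncorrelated with $X_1(t)$, hence independent of it, and
$\mathring X_1(t)=0$. Its law is that of $X$ conditioned on $X_1(t)=0$.

For a planar process $Z$ let $S(Z)$ be the limit in probability of
\[
 \sum_k\frac{Z_1(u_{k-1})+Z_1(u_k)}2\,\bigl(Z_2(u_k)-Z_2(u_{k-1})\bigr)
\]
along partitions of $[s,t]$ with mesh tending to $0$. For $Z=X$ this is the Stratonovich integral
$\int_s^tX_1\dd X_2+\frac12\omega_3(s,t)$. Since $v$ is absolutely continuous, bilinearity shows that
$S(\mathring X)$ exists too, and that
\begin{equation}\label{bilinear}
 S(X)=S(\mathring X)+X_1(t)\int_s^t\bigl(v_1\dd\mathring X_2+\mathring X_1\dd v_2\bigr)
 +X_1(t)^2\int_s^tv_1\dd v_2
\end{equation}
with Riemann--Stieltjes integrals.

\begin{definition}
The \emph{area variable} $Q_{s,t}$ of $H$ is the sum of four independent copies of $S(\mathring X)$.
\end{definition}

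The law of $Q_{s,t}$ is not affected by a change of the time variable. It also behaves simply under triangular
transformations.

\begin{lemma}\label{triang}
Let $T$ be a real invertible lower triangular matrix. The area variable of $THT^T$ has the law of
$\det T\cdot Q_{s,t}$.
\end{lemma}

\begin{proof}
The processes belonging to $THT^T$ can be realised as $TX$ and $T\mathring X$. The additional term in
$S(T\mathring X)$ caused by $T_{21}$ is a telescoping sum, which vanishes because
$\mathring X_1(s)=\mathring X_1(t)=0$.
\end{proof}

\section{The trace formula}\label{S3}

\begin{definition}
Let $\mu_H$ be the measure on $\mathcal D$ with density $h_1(s)h_1(t)/\omega_1(s,t)^2$.
\end{definition}

\begin{theorem}\label{main}
Let $H\in\mathbb H_{a,b}$ be definite, with discrete spectrum and $\int_a^bh_1<\infty$. For every Borel function
$f\colon\R\to[0,\infty)$ with $f(0)=0$,
\begin{equation}\label{trace}
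 \sum_{\lambda\in\sigma_H}\int_0^\infty f\Bigl(\frac x\lambda\Bigr)e^{-x}\,\frac{\mathrm dx}x
 =\int_{\mathcal D}\E f(Q_{s,t})\dd\mu_H(s,t)
\end{equation}
as an equality in $[0,\infty]$.
\end{theorem}

This is \eqref{intro1}, integrated against $f$. The proof has three steps. We first express the characteristic
function of $Q_{s,t}$ through one entry of $Y(t,s;z)$. We then observe that the same expression occurs in the
mixed derivative, with respect to $s$ and $t$, of the logarithm of that entry; this is the reason for taking four
copies of the area. Finally we let the endpoints tend to $-\infty$ and $b$.

\subsection{The characteristic function of the area}

For $(s,t)\in\mathcal D$ set
\begin{equation}\label{defD}
 D_{s,t}(z)\DE\frac{Y_{21}(t,s;z)}{z\,\omega_1(s,t)}=1+d_1(s,t)z+d_2(s,t)z^2+\ldots
\end{equation}
Explicitly, $\omega_1d_k$ is the lower left entry of the integral of $JH(u_k)\cdots JH(u_0)$ over
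$s<u_0<\dots<u_k<t$. Let $\Sigma_{s,t}$ be the set of zeros of $D_{s,t}$. By (F1) and Hadamard's theorem,
\begin{equation}\label{logD}
 -\log D_{s,t}(z)=-d_1z+\sum_{k\ge2}\zeta_k(s,t)\frac{z^k}k,\qquad
 \zeta_k(s,t)\DE\sum_{\lambda\in\Sigma_{s,t}}\lambda^{-k},
\end{equation}
for small $|z|$.

\begin{proposition}\label{levy}
For $(s,t)\in\mathcal D$ and $r\in\R$ we have $\E e^{irQ_{s,t}}=D_{s,t}(ir)^{-2}$.
\end{proposition}

\begin{proof}
By conjugation it suffices to consider $r>0$. Put $z=ir$, fix $\varepsilon>0$, and let $y$ be the solution of
\eqref{sys} with $y(t)=(-1/z,\varepsilon)^T$. We have $(\Im y_1\overline{y_2})'=-r\,y^*Hy\le0$, and
$\Im y_1\overline{y_2}=\varepsilon/r$ at $t$. Hence $\Im y_1\overline{y_2}>0$ on $[s,t]$. Therefore
$P\DE zy_1/y_2$ is well defined there, $\Re P<0$, and $P(t)=-1/\varepsilon$. Equation \eqref{sys} gives
\begin{equation}\label{riccati}
 \frac{y_2'}{y_2}=h_1P+zh_3,\qquad P'=-\bigl(h_1P^2+2zh_3P+z^2h_2\bigr).
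\end{equation}
Consider
\[
 L(u)\DE z\int_s^uX_1\dd X_2+\frac z2\omega_3(s,u)+\frac12P(u)X_1(u)^2-\frac12\int_s^u\frac{y_2'}{y_2}.
\]
By It\^o's formula and \eqref{riccati},
\[
 \mathrm dL=X_1\bigl(P\dd X_1+z\dd X_2\bigr)-\tfrac12X_1^2\bigl(h_1P^2+2zh_3P+z^2h_2\bigr)\dd u.
\]
So $e^L$ is a local martingale. It is bounded because $\Re z=0$ and $\Re P<0$. Thus $\E e^{L(t)}=1$, and
\[
 \Bigl(\E\,e^{irS(X)-X_1(t)^2/(2\varepsilon)}\Bigr)^4=\Bigl(\frac{y_2(t)}{y_2(s)}\Bigr)^2
 =\Bigl(\frac{\varepsilon}{\varepsilon Y_{11}+Y_{21}/z}\Bigr)^2,\qquad Y=Y(t,s;z).
\]
Divide by $\bigl(\E\,e^{-X_1(t)^2/(2\varepsilon)}\bigr)^4=\varepsilon^2/(\varepsilon+\omega_1)^2$ and let
$\varepsilon\to0$. By \eqref{bilinear} and the independence of $\mathring X$ and $X_1(t)$, the left-hand side
tends to $\bigl(\E e^{irS(\mathring X)}\bigr)^4$. The right-hand side tends to $D_{s,t}(z)^{-2}$.
\end{proof}

In particular, the law of $Q_{s,t}$ depends continuously on $(s,t)$. Its characteristic function is analytic at
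$0$, so all moments exist and
\begin{equation}\label{mgf}
 D_{s,t}(z)^{-2}=\sum_{k\ge0}\E Q_{s,t}^k\,\frac{z^k}{k!}\qquad\text{for small }|z|.
\end{equation}

\begin{lemma}\label{second}
For $(s,t)\in\mathcal D$ and $k\ge2$,
\[
 \E Q_{s,t}^2=6d_1^2-4d_2\le30\det\Omega(s,t),\qquad|\zeta_k(s,t)|\le\bigl(7\det\Omega(s,t)\bigr)^{k/2}.
\]
\end{lemma}

\begin{proof}
Comparing coefficients in \eqref{mgf} and \eqref{logD} gives $\E Q_{s,t}^2=6d_1^2-4d_2$ and
$\zeta_2=d_1^2-2d_2$. Moreover $|\zeta_k|\le\zeta_2^{k/2}$. Put $\delta\DE\sqrt{\det\Omega(s,t)}$. By
Lemma~\ref{triang} and Proposition~\ref{levy}, a lower triangular $T$ with $\det T=1$ changes neither the law of
$Q_{s,t}$ nor $D_{s,t}$. If $\delta=0$ we can achieve $\omega_2=0$, and then $Q_{s,t}=0$ and $D_{s,t}=1$.
Otherwise we can achieve $\Omega(s,t)=\delta I$. Then $\int_s^t\|H\|\le2\delta$, so that
$\delta|d_k|\le(2\delta)^{k+1}/(k+1)!$. Hence $|d_1|\le2\delta$ and $|d_2|\le\frac43\delta^2$.
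\end{proof}

\subsection{Integrating over subintervals}

For $(p,q)\in\mathcal D$ let $\mathcal D_{p,q}\DE\{(s,t)\in\mathcal D\mid p\le s,\ t\le q\}$.

\begin{proposition}\label{dirichlet}
Let $(p,q)\in\mathcal D$. Then
\begin{equation}\label{moments}
 \int_{\mathcal D_{p,q}}\E Q_{s,t}^k\dd\mu_H=(k-1)!\,\zeta_k(p,q),\qquad k\ge2,
\end{equation}
and \eqref{trace} holds with $\Sigma_{p,q}$ and $\mathcal D_{p,q}$ in place of $\sigma_H$ and $\mathcal D$.
\end{proposition}

\begin{proof}
\emph{Step 1: rectangles.}
We have $\partial_tY=zJH(t)Y$, $\partial_sY=-zYJH(s)$ and $\det Y=1$. Where $Y_{21}\ne0$, this gives
\[
 \frac{\partial_tY_{21}}{Y_{21}}=zh_1(t)\frac{Y_{11}}{Y_{21}}+zh_3(t),\qquad
 \partial_s\frac{Y_{11}}{Y_{21}}=\frac{zh_1(s)}{Y_{21}^2}.
\]
Since $\partial_s\partial_t\log\omega_1=h_1(s)h_1(t)/\omega_1^2$, it follows that
\begin{equation}\label{liouville}
 \partial_s\partial_t\log D_{s,t}(z)=\frac{h_1(s)h_1(t)}{\omega_1(s,t)^2}\bigl(D_{s,t}(z)^{-2}-1\bigr).
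\end{equation}
Let $p\le s_0<s_1<t_1<t_0\le q$ with $\omega_1(s_1,t_1)>0$. For small $|z|$ we have $|D_{s,t}(z)-1|<\frac12$
throughout $[s_0,s_1]\times[t_1,t_0]$, and each function differentiated above is absolutely continuous in the
variable concerned. We integrate \eqref{liouville} over this rectangle and compare coefficients, using
\eqref{logD} and \eqref{mgf}:
\begin{equation}\label{rect}
 \frac1{(k-1)!}\int\limits_{[s_0,s_1]\times[t_1,t_0]}\E Q_{s,t}^k\dd\mu_H
 =\zeta_k(s_0,t_0)-\zeta_k(s_1,t_0)-\zeta_k(s_0,t_1)+\zeta_k(s_1,t_1).
\end{equation}

\emph{Step 2: the diagonal does not contribute.}
For $N=4,8,16,\ldots$ choose nested partitions $p=u_0<\dots<u_N=q$ with
$\omega_1(u_{j-1},u_j)=\omega_1(p,q)/N$. Let $U_N$ be the union of the rectangles
$[u_{i-1},u_i]\times[u_{j-1},u_j]$ with $j\ge i+2$. These sets increase to $\mathcal D_{p,q}$. Summing
\eqref{rect} we get
\[
 \frac1{(k-1)!}\int_{U_N}\E Q_{s,t}^k\dd\mu_H
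 =\zeta_k(p,q)-\sum_{i=1}^{N-1}\zeta_k(u_{i-1},u_{i+1})+\sum_{i=1}^{N-2}\zeta_k(u_i,u_{i+1}).
\]
Since $\det\Omega\le\omega_1\omega_2$, the sum of $\det\Omega$ over all intervals occurring in the last two sums
is at most $5\omega_1(p,q)\omega_2(p,q)/N$. By Lemma~\ref{second} both sums tend to $0$. For even $k$, monotone
convergence now gives \eqref{moments}. For odd $k\ge3$ we use $|x|^k\le x^{k-1}+x^{k+1}$ and dominated
convergence.

\emph{Step 3: from moments to measures.}
Define two measures on $\R\setminus\{0\}$ by
\begin{equation}\label{measures}
 \Pi(\mathrm d\tau)\DE\int_{\mathcal D_{p,q}}\PP(Q_{s,t}\in\mathrm d\tau)\dd\mu_H,\qquad
 \Pi'(\mathrm d\tau)\DE\sum_{\lambda\in\Sigma_{p,q},\ \lambda\tau>0}e^{-\lambda\tau}\,\frac{\mathrm d\tau}{|\tau|}.
\end{equation}
For $k\ge2$ we have $\int\tau^k\dd\Pi'=(k-1)!\,\zeta_k(p,q)$. So the finite measures $\tau^2\Pi$ and
$\tau^2\Pi'$ have the same moments. The second one has a finite exponential moment, because
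$\sum\lambda^{-2}<\infty$. It is therefore determined by its moments, and $\Pi=\Pi'$.
\end{proof}

\subsection{Passing to the endpoints}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $c\in(a,b]$ be such that $H$ is integrable on $(a,c)$. For $p<a$,
\[
 Y_{21}(c,p;z)=Y_{21}(c,a;z)+z(a-p)Y_{22}(c,a;z),\qquad\omega_1(p,c)=\omega_1(a,c)+a-p.
\]
Hence $D_{p,c}\to Y_{22}(c,a;\cdot)$ locally uniformly as $p\to-\infty$. The expansion \eqref{logD} holds for the
limit function as well, so $\zeta_k(p,c)\to\sum_{\lambda\in\sigma_c}\lambda^{-k}$ for $k\ge2$. We pass to the
limit in \eqref{moments} as in Step~2 above and then repeat Step~3. This proves \eqref{trace} with $\sigma_c$ on
the left and integration over $\{(s,t)\in\mathcal D\mid t\le c\}$ on the right. In the limit circle case take
$c=b$.

Now let $H$ be in the limit point case. Suppose first that it ends with an indivisible interval $(c,b)$. Since
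$\int h_1<\infty$, we have $h_1=h_3=0$ there. Thus $\mu_H$ does not charge $\{t>c\}$. Moreover $y_2$ is constant on
$(c,b)$ for every solution $y$, and $y$ is square integrable with respect to $H$ exactly when $y_2(c)=0$. So
$\sigma_H=\sigma_c$, and we are done.

Otherwise let $c$ increase to $b$ through points as in (F2). The subspaces in (F2) increase and have dense union,
and $A_H^{-1}$ is compact. By the min--max principle, for each $k$ and each sign, the $k$-th largest positive
eigenvalue of $\pm A^{-1}_{H|_{(a,c)}}$ increases to that of $\pm A_H^{-1}$, where a missing eigenvalue counts
as $0$. Hence $\sum_{\lambda\in\sigma_c,\,\lambda\tau>0}e^{-\lambda\tau}$ increases to the corresponding sum over
$\sigma_H$, for every $\tau\ne0$. Monotone convergence on both sides gives \eqref{trace}.
\end{proof}

\section{Norms of the inverse and eigenvalue asymptotics}\label{S4}

In this section $H$ is as in Theorem~\ref{main}.

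\subsection{Schatten--von Neumann norms}

\begin{corollary}\label{norms}
For all $p,\tau>0$,
\begin{align}
 \Gamma(p)\sum_{\lambda\in\sigma_H,\ \pm\lambda>0}|\lambda|^{-p}&=\int_{\mathcal D}\E(Q_{s,t})_\pm^p\dd\mu_H,
 \label{zeta}\\
 \int_0^\infty e^{-\tau r}n_H^\pm(r)\,\frac{\mathrm dr}r&=\int_{\mathcal D}\PP(\pm Q_{s,t}>\tau)\dd\mu_H,
 \label{laplace}
\end{align}
and \eqref{intro2} and \eqref{intro3} hold. Moreover, with the iterated integrals $d_1,d_2$ from \eqref{defD} and
constants depending only on $p$,
\begin{equation}\label{determ}
 \sum_{\lambda\in\sigma_H}|\lambda|^{-p}\asymp\int_{\mathcal D}\bigl(3d_1^2-2d_2\bigr)^{p/2}\dd\mu_H.
\end{equation}
\end{corollary}

\begin{proof}
For \eqref{zeta} and \eqref{intro3} take $f(x)=x_\pm^p$ in \eqref{trace}. For \eqref{laplace} take the indicator
of $\{\pm x>\tau\}$. With $f(x)=1-\cos rx$ the left-hand side of \eqref{trace} is
\[
 \frac12\sum_{\lambda\in\sigma_H}\log\Bigl(1+\frac{r^2}{\lambda^2}\Bigr)
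 =\frac{r^2}2\int_0^\infty\frac{n_H(\sqrt x)}{x(x+r^2)}\dd x,
\]
which proves \eqref{intro2}. Finally, $Q_{s,t}$ is a limit in probability of quadratic polynomials in jointly
Gaussian variables. For such variables all $L^p$-norms with $0<p<\infty$ are equivalent \cite{Ja}. Together with
Lemma~\ref{second} this gives \eqref{determ}.
\end{proof}

Relation \eqref{determ} treats the ranges of $p$ in \cite{RW} and \cite{LRW} at once. The constants enter only in
its last step, where an $L^p$-norm is replaced by an $L^2$-norm.

\subsection{Asymptotics relative to a regularly varying function}

A positive measurable function $g$ is \emph{regularly varying} with index $\rho$ if $g(xr)/g(r)\to x^\rho$ as
$r\to\infty$, for each $x>0$. We use Karamata's theorem \cite[Theorem~1.7.1]{BGT}: if $U$ is the distribution
function of a measure on $[0,\infty)$ and $\rho,c\in[0,\infty)$, then $U(r)/g(r)\to c$ if and only if
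$g(r)^{-1}\int e^{-x/r}\dd U(x)\to c\,\Gamma(\rho+1)$.

\begin{theorem}\label{asy}
Let $g$ be regularly varying with index $\rho\ge0$, let $c\in[0,\infty)$, and fix a sign. The following are
equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $n_H^\pm(r)/g(r)\to c$ as $r\to\infty$.
\item For every $\kappa>1$,
\[
 \lim_{r\to\infty}\frac1{g(r)}\int_{\mathcal D}\PP\bigl(1<\pm rQ_{s,t}\le\kappa\bigr)\dd\mu_H
 =c\,\Gamma(\rho+1)\int_1^\kappa\frac{\mathrm dx}{x^{\rho+1}}.
\]
\end{enumerate}
If $\rho>0$, they are also equivalent to
\begin{enumerate}[label=\textup{(\roman*)},start=3]
\item $\displaystyle\lim_{r\to\infty}\frac1{g(r)}\int_{\mathcal D}\PP(\pm rQ_{s,t}>1)\dd\mu_H=c\,\Gamma(\rho)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\Theta(\tau)\DE\sum_{\pm\lambda>0}e^{-\tau|\lambda|}$. By Karamata's theorem, (i) is equivalent to
$\Theta(1/r)/g(r)\to c\,\Gamma(\rho+1)$. By Theorem~\ref{main} the integral in (ii) equals
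$\int_1^\kappa\Theta(x/r)\dd x/x$. As $\Theta$ is non-increasing, (i) implies (ii) by dominated convergence. The
same integral lies between $\Theta(\kappa/r)\log\kappa$ and $\Theta(1/r)\log\kappa$. Letting $r\to\infty$ and then
$\kappa\to1$ we obtain the converse.

Let $\rho>0$ and $U(r)\DE\int_0^rn_H^\pm(x)\dd x/x$. By \eqref{laplace} and Karamata's theorem, (iii) is
equivalent to $U(r)/g(r)\to c/\rho$. This follows from (i) by integration \cite[Proposition~1.5.8]{BGT}. It
implies (i) because $n_H^\pm(r)\log\kappa\le U(\kappa r)-U(r)\le n_H^\pm(\kappa r)\log\kappa$ for all $\kappa>1$.
\end{proof}

\section{Hamiltonians with a rough rotation angle}\label{S5}

Let $\varphi\colon[a,b]\to\R$ be continuous and not constant, and let $H=\xi_\varphi\xi_\varphi^T$. Then
$\det H=0$, and the Krein--de~Branges formula says only that $n_H(r)=\mathrm o(r)$. We assume that, for some
$\nu\in(0,1]$,
\begin{equation}\label{besov}
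 \int_a^{b-h}|\varphi(s+h)-\varphi(s)|^2\dd s\lesssim h^{2\nu},\qquad0<h<b-a,
\end{equation}
and put $\rho\DE1/(1+\nu)$.

\subsection{Determining the constant}

For $[s,s+\ell]\subseteq[a,b]$ define
\[
 \psi_{s,\ell}(u)\DE\ell^{-\nu}\Bigl(\varphi(s+\ell u)-\frac1\ell\int_s^{s+\ell}\varphi\Bigr),\qquad u\in[0,1].
\]
This is an element of the space $L_0^2$ of real functions in $L^2(0,1)$ with mean zero. Choosing $s$ uniformly in
$(a,b-\ell)$, we obtain a random element $\Psi_\ell$ of $L_0^2$.

For real $\psi\in L^2(0,1)$ let $Q[\psi]$ be the area variable on $(0,1)$ of
$H_\psi\DE\bigl(\begin{smallmatrix}1&\psi\\\psi&\psi^2\end{smallmatrix}\bigr)$. Here we may take for $X_1$ a
Brownian motion and put $X_2=\int\psi\dd X_1$. Then $\mathring X_1$ is a Brownian bridge and
$\mathring X_2=\int\psi\dd\mathring X_1$. So $Q[\psi]$ is linear in $\psi$, and
$\E Q[\psi]^2\le30\|\psi\|^2$ by Lemma~\ref{second}. Let $R$ be the sum of the squares of the four bridges. For
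$\psi\in C^1[0,1]$ the chain rule for Stratonovich integrals gives
\begin{equation}\label{Qpsi}
 Q[\psi]=\frac12\int_0^1\psi\dd R=-\frac12\int_0^1R(u)\psi'(u)\dd u.
\end{equation}
For general $\psi$ we read $\frac12\int\psi\dd R$ as the continuous extension $Q[\psi]$. A random $\psi$ is always
taken independent of the bridges.

\begin{theorem}\label{weyl}
Assume \eqref{besov}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\Psi_\ell$ converges in law to $\Psi$ as $\ell\to0$, then
\[
 \lim_{r\to\infty}\frac{n_H^\pm(r)}{r^\rho}=\frac{b-a}{\Gamma(\rho)}\,\E\,Q[\Psi]_\pm^\rho<\infty.
\]
\item More generally, let $\varepsilon_m\to0$ be positive and suppose that $\Psi_{\theta\varepsilon_m}$ converges
 in law to some $\Psi^\theta$ for each $\theta>0$. Then there are non-decreasing functions
 $N^\pm(r)\lesssim r^\rho$ such that $\varepsilon_mn_H^\pm(\varepsilon_m^{-1-\nu}r)\to N^\pm(r)$ at their points
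 of continuity. They are determined by
\begin{equation}\label{profile}
 \int_0^\infty e^{-\tau r}N^\pm(r)\,\frac{\mathrm dr}r
 =(b-a)\int_0^\infty\PP\bigl(\pm\theta^{1+\nu}Q[\Psi^\theta]>\tau\bigr)\frac{\mathrm d\theta}{\theta^2},
 \qquad\tau>0.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (ii).

\emph{Step 1: localisation.}
Split $[a,b]$ into finitely many intervals on each of which $\varphi$ stays within $\frac\pi4$ of a constant. On
each of them subtract this constant from $\varphi$, and call the resulting angle $\phi$. Let $\tilde n^\pm$ be the
sum, over these intervals $[p,q]$, of the counting functions of the sets $\Sigma_{p,q}$ belonging to
$\xi_\phi\xi_\phi^T$. By (F3), $\tilde n^\pm-n_H^\pm$ is bounded, so we may work with $\tilde n^\pm$.

Let $E_\ell$ be the set of $s$ for which $[s,s+\ell]$ lies in one of the intervals. Its complement in $(a,b)$ has
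measure $\mathrm O(\ell)$. For the rest of the proof $Q_{s,s+\ell}$ refers to $\xi_\phi\xi_\phi^T$.
Proposition~\ref{dirichlet} gives
\begin{equation}\label{Lambda}
 \Lambda^\pm(\tau)\DE\int_0^\infty e^{-\tau r}\tilde n^\pm(r)\frac{\mathrm dr}r
 =\int_0^\infty F^\pm(\ell,\tau)\frac{\mathrm d\ell}{\ell^2},
\end{equation}
where
\[
 F^\pm(\ell,\tau)\DE\int_{E_\ell}k(s,\ell)\,\PP(\pm Q_{s,s+\ell}>\tau)\dd s,\qquad
 k(s,\ell)\DE\frac{\ell^2\cos^2\phi(s)\cos^2\phi(s+\ell)}{\bigl(\int_s^{s+\ell}\cos^2\phi\bigr)^2}.
\]
We have $k\le4$, and $k\to1$ uniformly as $\ell\to0$.

\emph{Step 2: a majorant.}
By \cite[Lemma~6.3]{LRW}, $\det\Omega(s,t)=\frac12\int_s^t\int_s^t\sin^2(\varphi(x)-\varphi(y))\dd x\dd y$. So
\eqref{besov} yields $\int_{E_\ell}\det\Omega(s,s+\ell)\dd s\lesssim\ell^{2+2\nu}$. Lemma~\ref{second} and
Chebyshev's inequality now show that
\begin{equation}\label{majorant}
 F^\pm(\ell,\tau)\lesssim\min\{1,\ell^{2+2\nu}\tau^{-2}\},\qquad\ell,\tau>0.
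\end{equation}
Hence $\Lambda^\pm(\tau)\lesssim\tau^{-\rho}$. By monotonicity,
$\tilde n^\pm(r)\lesssim\Lambda^\pm(1/r)\lesssim r^\rho$ for all $r>0$.

\emph{Step 3: rescaling the area.}
For $s\in E_\ell$ let $\bar\phi$ be the mean of $\phi$ over $[s,s+\ell]$, and put
\[
 T\DE\begin{pmatrix}1/\cos\bar\phi&0\\-\ell^{-\nu}\sin\bar\phi&\ell^{-\nu}\cos\bar\phi\end{pmatrix},\qquad
 \eta(u)\DE T\xi_{\phi(s+\ell u)}
 =\begin{pmatrix}\cos\phi(s+\ell u)/\cos\bar\phi\\ \ell^{-\nu}\sin\bigl(\ell^\nu\psi_{s,\ell}(u)\bigr)\end{pmatrix}.
\]
Apply Lemma~\ref{triang} with the matrix $\ell^{-1/2}T$ and change the time variable. We see that
$\ell^{-1-\nu}Q_{s,s+\ell}$ has the law of the area variable of $\eta\eta^T$ on $(0,1)$. Since $\varphi$ is
uniformly continuous,
\[
 \bigl\|\eta\eta^T-H_{\psi_{s,\ell}}\bigr\|_{L^1}\le\mathrm o(1)\bigl(1+\|\psi_{s,\ell}\|^2\bigr),\qquad\ell\to0,
\]
uniformly in $s$. Let $\ell=\theta\varepsilon_m$ and choose $s$ uniformly in $E_\ell$. Then $\eta\eta^T$ converges
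in law, in $L^1$, to $H_{\Psi^\theta}$. The expression $D_{0,1}(ir)^{-2}$ is bounded by $1$ in modulus and is
$L^1$-continuous on the set of Hamiltonians with $\omega_1(0,1)>0$. By Proposition~\ref{levy}, therefore,
$\ell^{-1-\nu}Q_{s,s+\ell}$ converges in law to $Q[\Psi^\theta]$.

\emph{Step 4: conclusion.}
For all $\tau>0$ outside a countable set, the law of $\pm\theta^{1+\nu}Q[\Psi^\theta]$ has no atom at $\tau$ for
a.e.\ $\theta$. By Step~3, \eqref{majorant} and dominated convergence,
\[
 \varepsilon_m\Lambda^\pm(\varepsilon_m^{1+\nu}\tau)
 =\int_0^\infty F^\pm(\theta\varepsilon_m,\varepsilon_m^{1+\nu}\tau)\frac{\mathrm d\theta}{\theta^2}
\]
converges for such $\tau$ to the right-hand side of \eqref{profile}. The functions
$\varepsilon_m\tilde n^\pm(\varepsilon_m^{-1-\nu}r)$ are non-decreasing and $\lesssim r^\rho$. By Helly's theorem
every subsequence has a pointwise convergent subsequence. By dominated convergence its limit satisfies
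\eqref{profile} for the above $\tau$, and then for all $\tau$ by monotonicity and continuity. Uniqueness of the
Laplace transform proves (ii).

In the situation of (i) we can use any sequence $\varepsilon_m$, and the right-hand side of \eqref{profile} is
$(b-a)\tau^{-\rho}\,\E\,Q[\Psi]_\pm^\rho$. Since
$\int_0^\infty e^{-\tau r}r^{\rho-1}\dd r=\Gamma(\rho)\tau^{-\rho}$, assertion (i) follows.
\end{proof}

\subsection{Checking convergence and positivity}

Let $\mathcal G$ be the set of real functions in $C_c^\infty(0,1)$ with mean zero. It is dense in $L_0^2$.

\begin{lemma}\label{tight}
Assume \eqref{besov}. Then $\E\|\Psi_\ell\|^2$ is bounded as $\ell\to0$. If $\ell_m\to0$ and
$\E e^{i\langle\Psi_{\ell_m},g\rangle}$ converges for all $g$ in a dense subset of $L^2_0$, then $\Psi_{\ell_m}$
converges in law.
\end{lemma}

\begin{proof}
For $\ell\le(b-a)/2$, condition \eqref{besov} gives $\E|\Psi_\ell(u)-\Psi_\ell(u')|^2\lesssim|u-u'|^{2\nu}$. Hence
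$\E\|\Psi_\ell\|_{H^{\nu/2}(0,1)}^2$ is bounded. The embedding of this Sobolev space into $L^2(0,1)$ is compact,
so the laws are tight. The characteristic functionals of any two limit laws are continuous and agree on a dense
set, so there is only one limit law.
\end{proof}

If $\varphi$ is defined and bounded on $\R$, and $g\in L^1(\R)$ has mean zero, put
\[
 Z_\ell g(s)\DE\ell^{-\nu}\int_\R g(u)\varphi(s+\ell u)\dd u.
\]
For $g\in\mathcal G$ this equals $\langle\psi_{s,\ell},g\rangle$.

\begin{lemma}\label{nonzero}
Let $\varphi$ be bounded and continuous on $\R$ with
$\int_a^b|\varphi(s+h)-\varphi(s)|^2\dd s\lesssim|h|^{2\nu}$ for all $h\in\R$. Suppose that
Theorem~\ref{weyl}\,\textup{(ii)} applies with $\varepsilon_m=\beta^{-m}$, where $\beta>1$, and that
$N^+=N^-=0$. Then $Z_\ell g\to0$ in measure on $(a,b)$ as $\ell\to0$, for every Schwartz function $g$ with mean
zero.
\end{lemma}

\begin{proof}
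We first show that $\psi\in L_0^2$ vanishes if $Q[\psi]=0$ a.s. In that case each of the four independent
summands vanishes a.s. Write one of them as a function $S_\psi(w)$ of its bridge $w$. For
$f\in C_c^\infty(0,1)$,
\[
 S_\psi(w+f)+S_\psi(w-f)-2S_\psi(w)=\int_0^1\psi\,(f^2)'.
\]
For smooth $\psi$ this follows from $S_\psi(w)=-\frac12\int w^2\psi'$. It extends to all $\psi$ by continuity,
because the laws of $w\pm f$ and $w$ are equivalent by the Cameron--Martin theorem. The same equivalence shows
that the left-hand side vanishes a.s. By polarisation, $\psi$ is constant, hence zero.

By \eqref{profile} there is $\theta$ with $Q[\Psi^\theta]=0$ a.s., and so $\Psi^\theta=0$ a.s. If
$\ell\le\ell'\le\beta\ell$, then $\|\psi_{s,\ell}\|\le\beta^{\nu+1/2}\|\psi_{s,\ell'}\|$. Therefore
$\Psi_\ell\to0$ in probability as $\ell\to0$. If $g$ is bounded, has mean zero and is supported in $[-K,K]$, then
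$|Z_\ell g(s)|\lesssim\|\psi_{s-K\ell,2K\ell}\|$, which proves the assertion for such $g$. The general case
follows by approximation, since Minkowski's inequality gives
$\|Z_\ell g\|_{L^2(a,b)}\lesssim\int|g(u)||u|^\nu\dd u$ whenever $g$ has mean zero.
\end{proof}

\section{Examples}\label{S6}

In this section $[a,b]=[0,1]$ and $H=\xi_\varphi\xi_\varphi^T$. We write
$\check g(x)\DE\int g(u)e^{ixu}\dd u$. We start with a classical case, which serves as a check of the constants.

\begin{example}
Let $\varphi$ be absolutely continuous with $\varphi'\in L^2$. Then $\nu=1$ and
$\Psi(u)=\varphi'(s)(u-\frac12)$ with $s$ uniformly distributed. By \eqref{Qpsi},
$Q[\Psi]=-\varphi'(s)M$ with $M\DE\frac12\int_0^1R$. It is well known that $\E e^{-x^2M}=(x/\sinh x)^2$; see
\cite{BPY}. Hence
\[
 \sqrt\pi\,\E M^{1/2}=\int_0^\infty\E\bigl(1-e^{-x^2M}\bigr)\frac{\mathrm dx}{x^2}
 =\int_0^\infty\Bigl(\frac1{x^2}-\frac1{\sinh^2x}\Bigr)\dd x=1.
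\]
Theorem~\ref{weyl} gives $r^{-1/2}n_H^\pm(r)\to\frac1\pi\int_0^1(\varphi')_\mp^{1/2}$, in agreement with
\cite{AM}.
\end{example}

\subsection{Rotation given by fractional Brownian motion}

\begin{theorem}
Let $\varphi$ be a fractional Brownian motion with $\E|\varphi(t)-\varphi(s)|^2=|t-s|^{2\nu}$, where
$0<\nu<1$, and let $\rho=1/(1+\nu)$. Then almost surely $n_H^\pm(r)\sim c_\nu r^\rho$, where
\[
 c_\nu=\frac{\E\,(V_\nu/8)^{\rho/2}}{\Gamma(\rho/2)}\in(0,\infty),\qquad
 V_\nu\DE\frac{\Gamma(2\nu+1)\sin\pi\nu}{2\pi}\int_\R|\check R(x)|^2|x|^{1-2\nu}\dd x,
\]
and $R$ is extended by zero outside $[0,1]$. In particular, $c_{1/2}=(3/2)^{1/3}\,\Gamma(1/3)^{-2}$.
\end{theorem}

\begin{proof}
Condition \eqref{besov} holds almost surely by \cite{CKR}. Fix $g\in\mathcal G$. As a function of $s$, the process
$\langle\psi_{s,\ell},g\rangle$ is stationary and Gaussian, with covariance $\gamma((s-s')/\ell)$, where
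\[
 \gamma(x)=-\frac12\iint g(u)g(u')|x+u-u'|^{2\nu}\dd u\dd u'=\mathrm O\bigl((1+|x|)^{2\nu-2}\bigr).
\]
The variables $e^{i\langle\psi_{s,\ell},g\rangle}$ have mean $e^{-\gamma(0)/2}$, and their covariances are bounded
by $|\gamma((s-s')/\ell)|$. So their average over $s$ has variance $\mathrm O(\ell^\delta)$, with
$\delta=\delta(\nu)>0$. By the Borel--Cantelli lemma this average converges a.s.\ to $e^{-\gamma(0)/2}$ along
$\ell_k\DE k^{-2/\delta}$, simultaneously for a countable dense set of $g$.

If $\ell_{k+1}\le\ell\le\ell_k$ and $\vartheta=\ell/\ell_k$, then
$\langle\psi_{s,\ell},g\rangle=\langle\psi_{s,\ell_k},\vartheta^{-1-\nu}g(\cdot/\vartheta)\rangle$, and the last
test function tends to $g$ in $L^2$ as $k\to\infty$. By Lemma~\ref{tight}, for almost every path $\varphi$, the
elements $\Psi_\ell$ converge in law as $\ell\to0$. The limit $\Psi$ is a fractional Brownian motion minus its
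mean over $[0,1]$.

To find the law of $Q[\Psi]$, convolve a fractional Brownian motion on $\R$ with the Gaussian kernel of variance
$\varepsilon$. The derivative of the result is stationary, with spectral density
$\frac1{2\pi}\Gamma(2\nu+1)\sin(\pi\nu)|x|^{1-2\nu}e^{-\varepsilon x^2}$. Apply \eqref{Qpsi}, condition on $R$, and
let $\varepsilon\to0$. This gives $\E e^{irQ[\Psi]}=\E e^{-r^2V_\nu/8}$. So $Q[\Psi]$ has the law of
$\frac12V_\nu^{1/2}$ times an independent standard normal variable, and
\[
 \E\,Q[\Psi]_\pm^\rho=\frac{\Gamma(\frac{\rho+1}2)}{2^{1+\rho/2}\sqrt\pi}\,\E V_\nu^{\rho/2}.
\]
Theorem~\ref{weyl}\,(i) and the duplication formula for $\Gamma$ give the stated value of $c_\nu$.

Now let $\nu=\frac12$, so that $V\DE V_{1/2}=\int_0^1R^2$. The Green functions of $-\frac12\Delta$ and of
$-\frac12\Delta+|x|^4$ on $\R^4$, with pole at $0$, are $1/(2\pi^2|x|^2)$ and $U(|x|^2)/(2\pi^2|x|^2)$. Here $U$
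is the decaying solution of $2U''(y)=yU(y)$ with $U(0)=1$, that is, $U(y)=\Ai(2^{-1/3}y)/\Ai(0)$. Write the
difference of the two Green functions by the Feynman--Kac formula, as an integral over bridges from $0$ to $x$ of
duration $\ell$. The integrand is $\lesssim\min\{\ell,\ell^{-2}\}$ uniformly in $x$. Letting $x\to0$ we obtain
\[
 -\frac{U'(0)}{2\pi^2}=\int_0^\infty\frac{\E(1-e^{-\ell^3V})}{(2\pi\ell)^2}\dd\ell
 =\frac{\Gamma(2/3)}{4\pi^2}\,\E V^{1/3}.
\]
Since $-U'(0)=(3/2)^{1/3}\Gamma(2/3)/\Gamma(1/3)$, we get $\E(V/8)^{1/3}=(3/2)^{1/3}/\Gamma(1/3)$.
\end{proof}

The number $c_{1/2}=0.1595\ldots$ coincides with the integrated density of states at energy zero of the
Schr\"odinger operator with unit white noise potential, known from \cite{Ha}.

\subsection{Rotation given by a Weierstra{\ss} function}

\begin{theorem}\label{weier}
Let $0<\alpha<1<\alpha\beta$ and $\varphi(t)=\sum_{n\ge0}\alpha^n\cos(\beta^n\pi t)$. Put
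$\nu=-\log\alpha/\log\beta$ and $\rho=1/(1+\nu)$. There are continuous functions $G^\pm$ with period
$\log(\beta/\alpha)$ such that $G^++G^->0$ everywhere and
\[
 n_H^\pm(r)=r^\rho\bigl(G^\pm(\log r)+\mathrm o(1)\bigr),\qquad r\to\infty.
\]
The functions $N^\pm(r)=r^\rho G^\pm(\log r)$ are given by \eqref{profile} with $\varepsilon_m=\beta^{-m}$.
\end{theorem}

\begin{proof}
The function $\varphi$ is H\"older continuous on $\R$ with exponent $\nu$. For $g\in\mathcal G$ and $\theta>0$,
\[
 Z_{\theta\beta^{-m}}g(s)=\theta^{-\nu}\sum_{k\ge-m}\alpha^k
 \Re\bigl[\check g(\pi\theta\beta^k)e^{i\pi\beta^k\beta^ms}\bigr].
\]
Since $|\check g(x)|\lesssim\min\{1,|x|\}$ and $\alpha\beta>1$, the series over all $k\in\mathbb Z$ converges
uniformly. So $Z_{\theta\beta^{-m}}g(s)=A(\beta^ms)+\mathrm o(1)$ uniformly in $s$, with a Bohr almost periodic
function $A$. The function $e^{iA}$ is almost periodic too and has a mean value. By Lemma~\ref{tight},
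Theorem~\ref{weyl}\,(ii) applies with $\varepsilon_m=\beta^{-m}$.

Next we show that $N^\pm$ are continuous. Let $Y=Y(1,0;\cdot)$ and $M(r)\DE\max_{|z|\le r}\|Y(z)\|$. H\"older
continuity of $\varphi$ implies $\log M(r)\lesssim r^\rho$ for $r\ge1$; see \cite[\S7.2]{LRW}. Let $x$ be real with
$|x|\ge1$. As $\det Y=1$, one of $|Y_{21}(x)|$, $|Y_{22}(x)|$ is at least $1/(2M(|x|))$. Apply Jensen's formula to
this entry on the disc with centre $x$ and radius $|x|$, and use the interlacing in (F1). For $0<\delta<1$ we get
\[
 \#\{\lambda\in\sigma_H\mid|\lambda-x|\le\delta|x|\}\lesssim1+\frac{|x|^\rho}{\log(1/\delta)}.
\]
Thus $N^\pm$ have no jumps.

It follows that the monotone functions $\beta^{-m}n_H^\pm((\beta/\alpha)^mr)$ converge to $N^\pm(r)$ locally
uniformly, and that $N^\pm(\frac\beta\alpha r)=\beta N^\pm(r)$. This is the asserted asymptotic formula.

By monotonicity and this scaling relation, $N^++N^-$ is either positive on $(0,\infty)$ or identically zero.
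Choose a real Schwartz function $g$ such that $\check g(\pm\pi)=1$ and $\check g$ is supported in
$\{\pi/\beta<|x|<\pi\beta\}$. Then $Z_{\beta^{-m}}g(s)=\cos(\pi\beta^ms)$, which does not tend to $0$ in measure.
So Lemma~\ref{nonzero} excludes the second alternative.
\end{proof}

In particular $n_H(r)\asymp r^\rho$ for large $r$, and $\log M(r)\asymp r^\rho$ by Jensen's formula. These are the
growth rates conjectured after \cite[Theorem~7.4]{LRW}. We have not determined for which parameters $G^\pm$ are
non-constant.

\subsection{Rotation given by Riemann's function}

The last example is H\"older continuous only with exponent $\frac12$, so the H\"older estimate used in the
previous proof gives $n_H(r)\lesssim r^{2/3}$. The true exponent is smaller.

\begin{theorem}
Let $\varphi(t)=\sum_{n\ge1}n^{-2}\sin(\pi n^2t)$. Then $r^{-4/7}n_H^\pm(r)$ converge to finite limits $c^\pm$,
which are given by \eqref{intro4} with $\nu=\frac34$, and $c^++c^->0$.
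\end{theorem}

We use two results on the sums $S_N(s)\DE\sum_{n\le N}e^{\pi in^2s}$, with $s$ uniformly distributed in $(0,1)$.
For any $x_1,\ldots,x_k\in[0,1]$, the vector $N^{-1/2}(S_{x_1N},\ldots,S_{x_kN})$ converges in law as
$N\to\infty$ \cite{Ce}. The limit law of $N^{-1/2}S_N$ is not concentrated at $0$ \cite{Ma}.

\begin{proof}
By Parseval's identity on $(0,2)$,
\[
 \int_0^1|\varphi(s+h)-\varphi(s)|^2\dd s\lesssim\sum_{n\ge1}\min\{n^{-4},h^2\}\lesssim|h|^{3/2}.
\]
So we can take $\nu=\frac34$ and $\rho=\frac47$. For a bounded, piecewise continuous
$f\colon(0,\infty)\to\mathbb C$ with $f(x)=\mathrm O(x^{-2})$ at infinity, put
\[
 T_\ell f(s)\DE\ell^{1/4}\sum_{n\ge1}f(n\sqrt\ell)\,e^{\pi in^2s}.
\]
Parseval's identity also gives
\begin{equation}\label{thetaL2}
 \limsup_{\ell\to0}\|T_\ell f\|^2_{L^2(0,1)}\le2\int_0^\infty|f|^2.
\end{equation}
If $f$ is a step function with bounded support, then $T_\ell f$ converges in law by \cite{Ce}. By
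\eqref{thetaL2} this extends to all $f$ as above. For a real Schwartz function $g$ with mean zero,
\[
 Z_\ell g=\Im T_\ell f,\qquad f(x)\DE x^{-2}\check g(\pi x^2).
\]
By Lemma~\ref{tight}, $\Psi_\ell$ converges in law, and Theorem~\ref{weyl}\,(i) applies.

Suppose that $c^+=c^-=0$. Every complex $f\in C_c^\infty(0,\infty)$ arises from some $g$ as above. Applying
Lemma~\ref{nonzero} to the functions $g$ belonging to $f$ and to $if$, we find that $T_\ell f\to0$ in measure. By
\eqref{thetaL2} the same holds for the indicator of $(0,1]$. This contradicts \cite{Ma}.
\end{proof}

\end{document}
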